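# A near-linear bound for the crossing number in terms of the pair crossing number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a graph with pair crossing number $k$ has crossing number $O(k\log k)$. The best previous bound was $O(k^{3/2})$. The proof is elementary, uses no separator theorem, and works on every surface with the same constant. We also show that the two crossing numbers differ on every closed surface other than the sphere.

## 1. Introduction

In a *drawing* of a graph on a surface $\Sigma$, vertices are distinct points and edges are simple arcs that pass through no other vertices. Edges have finitely many common interior points, and each of these is a proper crossing of exactly two edges. As usual, all curves may be taken piecewise linear.

The *crossing number* $\mathrm{cr}_\Sigma(G)$ is the least number of crossings in a drawing of $G$. The *pair crossing number* $\mathrm{pcr}_\Sigma(G)$ is the least number of pairs of edges that cross. We omit the subscript for the plane. Clearly $\mathrm{pcr}\le\mathrm{cr}$, and Pach and Tóth [9] asked whether equality always holds.

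### Previous results

Write $k=\mathrm{pcr}(G)$. The successive upper bounds on $\mathrm{cr}(G)$ are as follows.

| Bound | Source |
|---|---|
| $2k^2$ | Pach and Tóth [9] |
| $O(k^2/\log k)$ | Valtr [17] |
| $O(k^2/\log^2k)$ | Tóth [15] |
| $O(k^{7/4}\log^{3/2}k)$ | Tóth [16] |
| $O(k^{3/2}\log^2k)$ | Matoušek [7] |
| $O(k^{3/2}\log k)$ | Karl and Tóth [4], using Lee [6] |
| $O(k^{3/2})$ | Solé Pi [14] |

The last four bounds rest on separator theorems for string graphs. To our knowledge, Solé Pi's bound is the best one known. Improving a result of Kolman and Matoušek [5], he also proved that every $n$-vertex graph satisfies
$$\mathrm{cr}(G)=O\Big(\log n\cdot\Big(\mathrm{pcr}(G)+\sum_v\deg(v)^2\Big)\Big).\tag{1}$$

Fox, Pach and Suk [1] proved a cubic bound for the local version of the problem. Gutowski, Jilg, Rutter and Wolff [2] proved equality of the two numbers for bipartite drawings between the boundary circles of an annulus. Schaefer and Štefankovič [12] recently noted that no example with $\mathrm{pcr}<\mathrm{cr}$ is known.

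### New results

**Theorem 1.** *Let $\Sigma$ be the plane or any other surface, and let $G$ be a graph with $\mathrm{pcr}_\Sigma(G)=k\ge1$. Then*
$$\mathrm{cr}_\Sigma(G)\le 2^{32}\,k\,(24+\ln k).$$

This lowers the exponent from $3/2$ to the optimal value $1$, up to one logarithmic factor. We have not tried to optimize the constant. Since $k\le n^4$ for a simple graph, Theorem 1 also gives $\mathrm{cr}(G)=O(\mathrm{pcr}(G)\log n)$. So the degree term in (1) can be deleted.

In the generality of Theorem 1, the two numbers need not be equal.

**Theorem 2.** *For every closed connected surface $\Sigma$ other than the sphere, there is a simple graph $G$ with $\mathrm{pcr}_\Sigma(G)<\mathrm{cr}_\Sigma(G)$.*

We do not decide whether equality holds in the plane, or whether the logarithm in Theorem 1 is needed. Theorem 1 is proved in Sections 2–5 without using any outside result. Theorem 2 is proved independently in Section 6.

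### Idea of the proof of Theorem 1

Choose an arc $b$, and reroute each arc that crosses it along $b$, from its first to its last crossing with $b$. If $d$ arcs cross $b$, this creates $O(d^2)$ new crossings, which we pay for individually.

Now suppose that an arc $P$ crosses $d$ others, and that $b$ is a uniformly random one of them. The number of arcs met by $P$ before its first crossing with $b$ is uniform on $\{0,\dots,d-1\}$. So is the number met after its last crossing with $b$. This holds however often the arcs cross. The potential $d\ln d$ therefore drops by about $d/2$ on average, and this pays for the new crossings.

The difficulty is that two arcs cut by the same $b$ can turn one crossing pair into four. We overcome it by counting the two parts of a rerouted arc as separate only with probability $1/8$. We must then allow $b$ to contain previously rerouted stretches, whose crossings get copied. By symmetry, the copies cancel on average against deleted crossings, up to an error that we can afford.

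Redrawing edges along other edges is a standard tool in this subject (see [15, 16, 17]). The $d\ln d$ calculation is familiar from quicksort [3] and from the randomized binary space partitions of Paterson and Yao [10]. A different averaging argument over redrawing moves is used in [2].

## 2. Marked drawings and their potential

Fix $G$, $\Sigma$ and $k=\mathrm{pcr}_\Sigma(G)\ge1$, and orient every edge. A *subarc* is a subinterval of an edge. Containment and disjointness of subarcs refer to these intervals, not to their images. Each crossing has two *branches*, namely its two preimages.

A *marked drawing* is a drawing of $G$, in which edges may also cross themselves finitely often, together with finitely many pairwise disjoint closed subarcs in the interiors of edges. These subarcs are the *pieces*. The maximal subarcs disjoint from all pieces are the *gaps*. We require that no end of a piece is a crossing, and that every crossing is of one of two kinds:

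- *live*: its branches lie in pieces of two different edges;
- *dead*: both branches lie in gaps.

A piece need not contain a crossing. Let $X$ be the number of dead crossings and $N$ the number of pieces.

Subarcs $\alpha,\beta$ are *adjacent*, written $\alpha\sim\beta$, if some live crossing has one branch in $\alpha$ and the other in $\beta$. Adjacent subarcs lie on different edges.

### Random blocks

A *run* is a subarc that starts at the start of a piece and ends at the end of a piece. In particular, a piece is a run. Let $|a|$ be the number of pieces in the run $a$.

Let $\omega$ be a set of gaps, whose members we call *cut*. The *$\omega$-blocks* are the maximal runs containing no cut gap. Every piece lies in exactly one $\omega$-block. A *random cut set* contains each gap independently with probability
$$q=1/8.$$

For a run $a$, let $m(a)$ be the probability that $a$ is a block of a random cut set. These events are independent for runs on different edges. Every piece $P$ satisfies
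$$m(P)\ge q^2,\qquad \sum_{a\supseteq P}m(a)=1,\qquad \sum_{a\supseteq P}m(a)|a|\le 2^4,\qquad \sum_{a\supseteq P}m(a)|a|^2\le 2^9.\tag{2}$$
For the last two bounds, note that the size of the block containing $P$ is dominated by a sum of two geometric variables. Each has mean $1/q$ and second moment at most $2/q^2$.

For a subarc $\alpha$, let $d_\omega(\alpha)$ be the number of $\omega$-blocks adjacent to $\alpha$, and put
$$\delta(\alpha)=\mathbb E\,d_\omega(\alpha)=\sum_{a\sim\alpha}m(a).$$
Here and below, the letters $a,b,c$ range over runs and $P$ ranges over pieces. Note that either $\delta(\alpha)=0$, or $d_\omega(\alpha)\ge1$ for every $\omega$.

An *$\alpha$-link* is a subarc of another edge between two consecutive live crossings of that edge with $\alpha$. Different $\alpha$-links contain disjoint sets of gaps.

Let $\varphi(x)=x\ln x$ for $x\ge1$, and $\varphi(x)=0$ for $0\le x\le1$. This function is convex and nondecreasing.

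**Lemma 3.** *For every subarc $\alpha$,*
$$\varphi(\delta(\alpha))\le\mathbb E\,\varphi(d_\omega(\alpha))\le\varphi(\delta(\alpha))+1.$$

*Proof.* The lower bound is Jensen's inequality. For the upper bound, write $d=d_\omega(\alpha)$ and $\delta=\delta(\alpha)$. We may assume $\delta\ge1$.

The variable $d$ equals the number of edges adjacent to $\alpha$ plus the number of $\alpha$-links that contain a cut gap. It is thus a sum of independent $\{0,1\}$-variables, so $\operatorname{Var}d\le\delta$. Take expectations in
$$d\ln d=d\ln\delta+d\ln(d/\delta)\le d\ln\delta+d(d/\delta-1).$$
The right side has mean $\varphi(\delta)+(\operatorname{Var}d)/\delta\le\varphi(\delta)+1$. ∎

### The potential

For a marked drawing $D$ and a cut set $\omega$, let $\kappa(D,\omega)$ be the number of unordered pairs of adjacent $\omega$-blocks, and let
$$h(D,\omega)=\sum_P\varphi(d_\omega(P)).$$
Cutting more gaps refines the blocks. Hence **both $\kappa$ and $h$ are nondecreasing in $\omega$**.

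Let $K$ and $H$ be the expectations of $\kappa$ and $h$ for a random cut set. Define
$$L=48+2\ln k,\qquad \Phi=X+N+2^{21}H+2^{30}LK.$$

Take a drawing with $k$ crossing pairs, and on each crossed edge mark one piece containing all its crossings. Then $X=0$, $N\le2k$, $K=k$ and $H\le2k\ln k$. So this marked drawing has $\Phi\le2^{31}Lk$.

The numbers $K$ and $H$ depend only on the sequence of pieces along each edge and on which pieces are adjacent. Therefore $\Phi$ takes only finitely many values below any given bound.

**From now on, $D$ is a marked drawing of $G$ on $\Sigma$ that minimizes $\Phi$.** In particular,
$$X+N\le\Phi(D)\le2^{31}Lk.\tag{3}$$

**Lemma 4.** *In $D$, no edge crosses itself, and any two gaps cross at most once.*

*Proof.* Suppose that an edge crosses itself. This crossing is dead. Delete the loop between its branches, together with the pieces on the loop. Then $X$ decreases and $N$ does not increase.

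The gaps containing the two branches, which may coincide, become one gap. Give it the cut status of the first of them, and keep the status of all other surviving gaps. This turns a random cut set into a random cut set. Surviving pieces that were in one block remain in one block, and there are no new live crossings. So $K$ and $H$ do not increase, which contradicts minimality.

Next suppose that two gaps cross at two points. Exchange their subarcs between these points, and pull the curves apart at the two resulting touchings. This gives a marked drawing, since any new self-crossings are dead. It has smaller $X$ and the same $N,K,H$, again a contradiction. ∎

We will show that $D$ has no live crossing. **Suppose, for a contradiction, that it has one.**

Then $N\ge1$, and (3) gives
$$1+\ln(2N)\le1+32\ln2+\ln k+\ln L\le24+\ln k+L/2=L.$$
Consequently,
$$\varphi\text{ is }L\text{-Lipschitz on }[0,2N].\tag{4}$$

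## 3. The shortcut move

For adjacent runs $a,b$, let $I(a,b)$ be the smallest subarc of $a$ containing all live crossings of $a$ with $b$. It may be a single point. We write
$$I(a,b)\Subset I(a,c)$$
if $a\sim b$, $a\sim c$, and $a$ has live crossings with $c$ both strictly before and strictly after $I(a,b)$.

Fix a run $b$ and a cut set $\omega$. We do **not** require $b$ to be an $\omega$-block. Let $\mathcal A$ be the set of $\omega$-blocks adjacent to $b$. We define a new marked drawing $D'=D(b,\omega)$.

By Lemma 4, the edge containing $b$ is simple. Choose a thin closed disc $T$ around $b$. Identify it with a round disc so that the drawing meets $T$ exactly in the horizontal diameter $b$ and in one vertical chord for each crossing on $b$. Take $T$ thin enough that each vertical chord lies in the interior of a piece or of a gap.

For each $a\in\mathcal A$, extend $I(a,b)$ at both ends to include the whole vertical chords through its ends. Call the resulting subarc $J_a$. These subarcs are pairwise disjoint, because they lie in different blocks. Delete $J_a$ and join its ends by a straight chord of $T$, called the *detour* of $a$. Perturb the detours slightly to avoid triple points.

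The pieces of $D'$ are the remaining parts of the old pieces, except that the pieces in $b$ are unmarked. Thus each detour is a new gap, and $b$ merges with its two neighbouring gaps into one gap.

Every live crossing on $b$ lies in some $I(a,b)$ with $a\in\mathcal A$. So all vertical chords lying in pieces have been deleted, and every crossing of $D'$ inside $T$ is dead. Outside $T$ we have only deleted crossings. Hence $D'$ is a marked drawing, and its live crossings form a subset of those of $D$. It has at most $N+|\mathcal A|\le2N$ pieces.

### The inherited cut set

Now let $\omega$ be random. Define a cut set $\omega'$ of $D'$ as follows.

- The gap containing $b$ takes the status of the old gap just before $b$.
- All other surviving old gaps keep their status.
- Each detour is cut independently with probability $q$. Let $\xi_a$ be the indicator that the detour of $a$ is cut.

For blocks $a\notin\mathcal A$, put $\xi_a=0$. The definition gives the following property.

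> **(B)** Let $a$ be an $\omega$-block. If $\xi_a=0$, then what remains of the pieces of $a$ lies in one $\omega'$-block. If $\xi_a=1$, then the part before $J_a$ lies in one $\omega'$-block and the part after $J_a$ lies in another.

This includes blocks on the same edge as $b$. If such a block has pieces on both sides of $b$, then the gap just before $b$ is not cut.

The drawing $D'$ depends on $\omega$, so $\omega'$ need not be distributed as a random cut set of $D'$. The next lemma shows that the bias is in our favour.

**Lemma 5.** *For each fixed run $b$,*
$$\mathbb E\,K(D')\le\mathbb E\,\kappa(D',\omega')\qquad\text{and}\qquad\mathbb E\,H(D')\le\mathbb E\,h(D',\omega').$$

*Proof.* A $b$-link is contained in some $I(a,b)$ with $a\in\mathcal A$ exactly when it contains no cut gap. So $D'$ is determined by the set of $b$-links without a cut gap. Condition on this set.

The gaps in these links are deleted. Each other $b$-link survives, and the statuses of its gaps have the product distribution conditioned on at least one cut. Different links are independent. All remaining gaps of $D'$ are cut with probability $q$, independently of each other and of the links.

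A product distribution conditioned on at least one cut can be coupled to contain an unconditioned sample: take an unconditioned sample, and if it is empty, resample until it is not. Thus, under our conditioning, $\omega'$ can be coupled to contain a random cut set of $D'$. The lemma follows because $\kappa$ and $h$ are nondecreasing in the cut set. ∎

## 4. The average effect of a move

For a function $F$ of marked drawings, put
$$\Delta F=\sum_b m(b)\,\mathbb E\big[F(D(b,\omega))-F(D)\big].$$
By minimality, $\Delta\Phi\ge0$. We estimate the terms of $\Delta\Phi$ using three nonnegative quantities of $D$:
$$R=\sum_P\delta(P),\qquad S=\sum_P\delta(P)^2,\qquad Z=\sum_{(a,b,c):\ I(a,b)\Subset I(a,c)}m(a)m(b)m(c).$$
Since $D$ has a live crossing, $R>0$.

**Lemma 6.** $\Delta(X+N)\le2^{20}S$.

*Proof.* Let $\ell(\alpha)$ be the number of dead crossings of $D$ on a subarc $\alpha$. Fix $b$ and $\omega$. Put $n=|\mathcal A|$, and let $u$ be the total number of gaps contained in the subarcs $I(a,b)$, $a\in\mathcal A$.

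*Deleted crossings.* The move deletes every dead crossing on these subarcs. The sum $\sum_{a\in\mathcal A}\ell(I(a,b))$ counts such a crossing twice only if it is a crossing between two of the $u$ gaps. By Lemma 4, the number of deleted dead crossings is at least
$$\sum_{a\in\mathcal A}\ell(I(a,b))-\binom u2.$$

*New crossings.* The detours and the diameter $b$ have at most $\binom{n+1}2$ crossings among themselves. The detour of $a$ crosses a surviving vertical chord at most once, and only if that chord passes through a dead crossing on $I(b,a)$. This gives at most $\ell(I(b,a))$ further crossings for each $a$.

The number of pieces grows by at most $n$. Put $w=\sum_{a\in\mathcal A}|a|$. Then $w\ge n+u$, so $\binom{n+1}2+n+\binom u2\le2w^2$. Hence $X+N$ grows by at most
$$\sum_{a\in\mathcal A}\big(\ell(I(b,a))-\ell(I(a,b))\big)+2w^2.$$
Take expectations and sum over $b$ with weights $m(b)$. The first term contributes
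$$\sum_{(a,b):\ a\sim b}m(a)m(b)\big(\ell(I(b,a))-\ell(I(a,b))\big)=0,$$
as we see by exchanging $a$ and $b$.

For the second term, let $t$ be the number of pieces adjacent to $b$. Each of them is the first piece of its block with probability at least $q$, so $\delta(b)\ge qt$. Moreover, $w$ is at most the sum, over these $t$ pieces, of the sizes of their blocks. By Cauchy–Schwarz and (2),
$$\mathbb E\,w^2\le2^9t^2\le2^{15}\delta(b)^2.$$
Finally, $\delta(b)\le\sum_{P\subseteq b}\delta(P)$. Using Cauchy–Schwarz and (2) again,
$$\sum_bm(b)\delta(b)^2\le\sum_P\delta(P)^2\sum_{b\supseteq P}m(b)|b|\le2^4S.$$
Therefore $\Delta(X+N)\le2\cdot2^{15}\cdot2^4S$. ∎

**Lemma 7.** $\Delta K\le-Z/4-R/128$.

*Proof.* For a run $b$ and adjacent runs $a,c$, define two indicators:

- $p_b(a,c)=1$ if $I(a,b)\Subset I(a,c)$.
- $r_b(a,c)=1$ if $I(a,c)\Subset I(a,b)$, or if $a$ is a single piece contained in $b$.

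The two alternatives defining $r_b$ are mutually exclusive, because the first puts $a$ and $b$ on different edges.

Fix $b$ and $\omega$. Every adjacent pair of $\omega'$-blocks arises from a surviving live crossing of some adjacent pair $\{a,c\}$ of $\omega$-blocks. We bound the number of pairs arising from a given $\{a,c\}$.

If $r_b(a,c)=1$ or $r_b(c,a)=1$, then no live crossing between $a$ and $c$ survives, and the number is zero. In every case, (B) bounds the number by
$$\big(1+p_b(a,c)\xi_a\big)\big(1+p_b(c,a)\xi_c\big)\le1+2p_b(a,c)\xi_a+2p_b(c,a)\xi_c.$$
Combining these two observations, the number is always at most
$$1+\Big(2p_b(a,c)\xi_a-\tfrac12r_b(a,c)\Big)+\Big(2p_b(c,a)\xi_c-\tfrac12r_b(c,a)\Big).$$

Adjacent runs $a,c$ are both blocks with probability $m(a)m(c)$. So Lemma 5 gives
$$\Delta K\le\sum_b\ \sum_{(a,c):\ a\sim c}m(a)m(b)m(c)\Big(2q\,p_b(a,c)-\tfrac12r_b(a,c)\Big).$$

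The weighted sum of $p_b(a,c)$ is $Z$. The first alternative in $r_b$ also has weighted sum $Z$, by exchanging $b$ and $c$. By (2), the second alternative has weighted sum
$$\sum_Pm(P)\delta(P)\sum_{b\supseteq P}m(b)\ge q^2R.$$
Thus $\Delta K\le(2q-\frac12)Z-\frac12q^2R$, which is the claim. ∎

**Lemma 8.** $\Delta H\le-S/2+3R+16LZ$.

*Proof.* Fix $b$ and $\omega$. If $P\not\sim b$, then the piece $P$ either survives whole or disappears.

If $P\sim b$, let $P_b^-$ be the part of $P$ strictly before its first live crossing with $b$, and $P_b^+$ the part strictly after its last one. Then $P$ leaves at most one new piece in $P_b^-$, at most one in $P_b^+$, and no others.

Put
$$y(P)=\sum_{a\in\mathcal A:\ I(a,b)\Subset I(a,P)}\xi_a.$$
Let $P'\subseteq P$ be a piece of $D'$. By (B), the number of $\omega'$-blocks adjacent to $P'$ in $D'$ is at most $d_\omega(P')+y(P)$, where $d_\omega$ is measured in $D$. This number is also at most $2N$. By (4) and the monotonicity of $\varphi$,
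$$h(D',\omega')-h(D,\omega)\le\sum_{P\sim b}\Big[\varphi(d_\omega(P_b^-))+\varphi(d_\omega(P_b^+))-\varphi(d_\omega(P))\Big]+2L\sum_Py(P).\tag{5}$$
By Lemma 5, we may bound $\Delta H$ by taking expectations in (5) and summing over $b$ with weights $m(b)$.

*The last term of (5).* Every piece is a run with $m(P)\ge q^2$. So this term contributes
$$2Lq\sum_{(a,b,P):\ I(a,b)\Subset I(a,P)}m(a)m(b)\le2Lq\cdot q^{-2}Z=16LZ.$$

*The first term of (5).* Fix a piece $P$ with $\delta=\delta(P)>0$, so that $\delta\ge1$. By Lemma 3, its contribution is at most
$$\sum_{b\sim P}m(b)\Big[\varphi(\delta(P_b^-))+\varphi(\delta(P_b^+))+2-\varphi(\delta)\Big].\tag{6}$$

List the runs adjacent to $P$ as $b_1,\dots,b_s$, in the order of their first live crossings along $P$, breaking ties arbitrarily. Put $\sigma_i=\sum_{j\le i}m(b_j)$, so that $\sigma_0=0$ and $\sigma_s=\delta$. Every run adjacent to $P_{b_i}^-$ precedes $b_i$ in the list. Hence $\delta(P_{b_i}^-)\le\sigma_{i-1}$, and
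$$\sum_{b\sim P}m(b)\varphi(\delta(P_b^-))\le\sum_{i=1}^s(\sigma_i-\sigma_{i-1})\varphi(\sigma_{i-1})\le\int_0^\delta\varphi(x)\,dx=\frac{\delta^2\ln\delta}2-\frac{\delta^2-1}4.$$
Reading $P$ backwards gives the same bound for $P_b^+$. So (6) is at most
$$\delta^2\ln\delta-\frac{\delta^2-1}2+2\delta-\delta^2\ln\delta\le-\frac{\delta^2}2+3\delta.$$
Summing over $P$ completes the proof. ∎

## 5. Proof of Theorem 1

By Lemmas 6, 7 and 8,
$$\begin{aligned}
\Delta\Phi&\le2^{20}S+2^{21}\Big(-\frac S2+3R+16LZ\Big)-2^{30}L\Big(\frac Z4+\frac R{128}\Big)\\
&=(2^{25}-2^{28})LZ+2^{21}(3-4L)R<0.
\end{aligned}$$
This contradicts $\Delta\Phi\ge0$. Hence $D$ has no live crossing.

By Lemma 4, $D$ is therefore an ordinary drawing of $G$ with exactly $X$ crossings. By (3),
$$\mathrm{cr}_\Sigma(G)\le X\le2^{31}Lk=2^{32}k(24+\ln k).\qquad∎$$

## 6. Proof of Theorem 2

We use weighted edges and a rigid frame of heavy edges. These devices were used by Pelsmajer, Schaefer and Štefankovič [11] to separate the odd crossing number from the crossing number.

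We need one known result. The *face-width* of an embedded graph is the least number of points in which a noncontractible closed curve meets it.

**Uniqueness theorem** (Mohar [8]; Seymour and Thomas [13]). *For each closed connected surface $\Sigma$ other than the sphere, there is a number $\rho$ with the following property. If a simple 3-connected graph has an embedding in $\Sigma$ of face-width at least $\rho$, then this is its only embedding in $\Sigma$, up to homeomorphisms of $\Sigma$.*

### Weighted edges

Let $W$ be a graph with positive integer edge weights $w$. The *cost* of a drawing is the sum of $w(f)w(g)$ over all crossings, where $f,g$ are the edges that cross. The *pair cost* counts each crossing pair only once.

Form a simple graph $G$ by replacing each edge $f$ with $w(f)$ internally disjoint paths of length two. Given a drawing of $W$, draw these paths in parallel, with their middle vertices close to one end of $f$. This shows that $\mathrm{pcr}_\Sigma(G)$ is at most the pair cost of the drawing.

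Conversely, given a drawing of $G$, choose one path for each edge of $W$, uniformly and independently, and delete any loops in the chosen curves. The expected cost is at most the number of crossings of the drawing of $G$. So $\mathrm{cr}_\Sigma(G)$ is at least the minimum cost of a drawing of $W$.

It thus suffices to find a weighted graph whose minimum pair cost is less than its minimum cost.

### A network on $\Sigma$

In a closed disc, take a horizontal diameter with points $s,p_1,p_2,p_3,p_4,t$ in this order, where $s$ and $t$ are its ends. Through each $p_i$ draw a vertical chord with ends $x_i,y_i$.

- If $\Sigma$ is nonorientable, put all the $x_i$ above the diameter.
- If $\Sigma$ is orientable, put $x_1,x_4$ above it and $x_2,x_3$ below it.

For $i=1,2$, attach a band to the disc from $y_i$ to $y_{i+2}$. Attach it so that the side of the chord facing $s$ at $y_i$ continues to the side facing $s$ at $y_{i+2}$.

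The ends of the two bands alternate on the boundary circle. In the first case both bands are twisted, and we obtain a projective plane with two holes. In the second case neither is twisted, and we obtain a torus with one hole. In either case the result embeds in $\Sigma$.

Let $\Gamma\subset\Sigma$ be the graph formed by the five edges along the diameter, the four edges $p_ix_i$, and two edges $\beta_1,\beta_2$. Here $\beta_i$ runs from $p_i$ through $y_i$, the band and $y_{i+2}$ to $p_{i+2}$. Give $\beta_1$ and $\beta_2$ length $2M+1$, and give all other edges length $M$. The integer $M$ will be large.

### The weighted graph

Take a simplicial triangulation $\mathcal T$ of $\Sigma$ that contains a subdivision of $\Gamma$. Its dual graph $F$ is simple and 3-connected. After sufficiently many barycentric subdivisions of $\mathcal T$, we may assume that:

- the uniqueness theorem applies to $F$;
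- for each $z\in\{s,t,x_1,x_2,x_3,x_4\}$ there is a triangle $\hat z$ of $\mathcal T$ meeting $\Gamma$ only in $z$, and these six triangles are pairwise disjoint.

Fix $\mathcal T$, independently of $M$. Divide the length of each edge of $\Gamma$ into integers, as evenly as possible, among the edges of $\mathcal T$ that form it. Give every other edge of $\mathcal T$ length $100M$.

Let the weight of an edge of $F$ be the length of its dual edge. The triangles $\hat z$ are vertices of $F$. Obtain $W$ from $F$ by adding
$$f_1=\hat x_1\hat x_3\ \text{ and }\ f_2=\hat x_2\hat x_4\ \text{ of weight }5,\qquad f_0=\hat s\hat t\ \text{ of weight }1.$$

### A drawing of pair cost $45M+20$

Keep $F$ embedded. For $i=1,2$, route $f_i$ along the *band route* $x_i\,p_i\,\beta_i\,p_{i+2}\,x_{i+2}$. Route $f_0$ along the diameter. The crossings with $F$ cost
$$2\cdot5(4M+1)+5M=45M+10.$$
The only other crossing pairs are $\{f_0,f_1\}$ and $\{f_0,f_2\}$. So the pair cost is $45M+20$.

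### Every drawing costs at least $45M+21$

Suppose that a drawing costs at most $45M+20$. All weights in $F$ are $\Omega(M)$, so for large $M$ no two edges of $F$ cross. By the uniqueness theorem, we may assume that $F$ has its original embedding.

Each $f_i$ traces a walk in $\mathcal T$, given by the faces of $F$ that it visits. Its crossings with $F$ cost its weight times the length of this walk. The walk is nontrivial and cannot use an edge of length $100M$. So it lies in $\Gamma$ and joins the two corresponding leaves.

The walks of $f_1,f_2,f_0$ have lengths at least $4M,4M,5M$, which already costs $45M$. For $M>20$, no walk can exceed its lower bound by $M$ or more. Only the following routes remain:

- For $i=1,2$, the edge $f_i$ takes its band route or the *straight route* $x_ip_ip_{i+1}p_{i+2}x_{i+2}$.
- The edge $f_0$ takes the diameter, or $s\,p_1\,\beta_1\,p_3p_4t$, or $s\,p_1p_2\,\beta_2\,p_4t$.

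Suppose that one route joins another from one side and leaves it on the other side. Then the corresponding curves cross. Indeed, the faces of $F$ along the common subpath, which may be a single vertex, glue to a disc in which the two curves have alternating ends.

If $f_1$ and $f_2$ both take their straight routes, they cross along $p_2p_3$, because $x_2$ and $x_3$ lie on the same side of the diameter. If exactly one takes its straight route, they cross at $p_2$ or $p_3$. In these cases the cost is at least $45M+25$.

So both take their band routes, which adds $10$ to the cost. If $f_0$ takes the diameter, it crosses each of them twice, and the cost is at least $45M+30$.

Otherwise $f_0$ uses some $\beta_i$, which adds $1$. By the way the band was attached, $f_0$ crosses $f_i$ along $\beta_i$. It also crosses the other edge of weight $5$, at $p_4$ if $i=1$ and at $p_1$ if $i=2$. The cost is then at least
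$$45M+10+1+5+5=45M+21.$$

Every case gives a contradiction. Hence $\mathrm{pcr}_\Sigma(G)\le45M+20<\mathrm{cr}_\Sigma(G)$. ∎
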